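\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\L}{\mathbb L}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\p}{\mathfrak p}
\newcommand{\cl}{\overline}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ang}[1]{\left\langle{#1}\right\rangle}

\title[Mixed Tate classifying stacks and Noether's problem]{A mixed Tate classifying stack with trivial motivic class which is not stably rational}
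\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finite solvable group $G$ whose classifying stack over $\C$ is mixed Tate and has class $1$ in the Grothendieck ring of stacks, but whose linear quotients $V/G$ are not retract rational. Totaro asked whether six properties of $BG$ are equivalent. Our example shows that the other five, even taken together, do not imply stable rationality. The obstruction comes from the $3$-adic reduction of families of $G$-torsors.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, let $BG$ be its classifying stack over $\C$, and let $V$ be a faithful complex representation of $G$. The stable birational type of $V/G$ depends only on $G$. Noether's problem, in its stable form, asks whether $V/G$ is stably rational; if it is, one says that $BG$ is stably rational. The counterexamples of Saltman \cite{saltman}, Bogomolov \cite{bogomolov} and Peyre \cite{peyre} are detected by unramified cohomology, and hence by the motive of $BG$.

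Does the motive always detect the failure of stable rationality? Totaro \cite[Section 9]{totaro} made this question precise by asking whether the following properties are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $BG$ is stably rational;
\item the birational motive of $BG$ is trivial;
\item $\set{BG}=1$ in Ekedahl's Grothendieck ring $K_0(\on{Stacks}_\C)$;
\item $BG$ has the weak Chow K\"unneth property;
\item $BG$ has the Chow K\"unneth property;
\item $BG$ is mixed Tate.
\end{enumerate}
He showed that (vi)$\Rightarrow$(v)$\Rightarrow$(iv)$\Rightarrow$(ii). Ekedahl \cite{ekedahl-inv} proved that a non-zero unramified Brauer group rules out (iii), and Scavia \cite{scavia-nr} found further groups violating (iii) by means of unramified cohomology of degree three. In \cite{scavia-mt}, which is the starting point of this paper, Scavia proved that (vi) forces the image of $\set{BG}$ in the localized Grothendieck ring of $\Z_\ell$-linear Chow motives to be $1$, so that Ekedahl's invariants are trivial. All of these results support a positive answer. We show that the answer is negative.

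\begin{thm}\label{main}
There exists a finite solvable group $G$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $BG$ is mixed Tate, with integer coefficients.
\item $\set{BG}=1$ in $K_0(\on{Stacks}_\C)$.
\item For every faithful complex representation $V$ of $G$, the variety $V/G$ is not retract rational. In particular, $BG$ is not stably rational.
\end{enumerate}
\end{thm}

\begin{cor}\label{main-cor}
Properties (ii)--(vi) together do not imply (i).
\end{cor}

By \cite[Theorem 2.1]{totaro}, the smooth projective models of our $V/G$ are universally $\on{CH}_0$-trivial, and they have trivial unramified cohomology with coefficients in every cycle module. Varieties with Tate motive which are not stably rational are known, for instance certain Barlow surfaces; see \cite[Section 4]{totaro}. Two recent papers go beyond $\on{CH}_0$ by degeneration. Gong, Liang and Xu \cite{glx} use the motivic volume to find a retract rational variety which is not stably rational, and the paper \cite{stablyA1} uses tensor differential forms in characteristic $2$ to separate universal $\on{CH}_0$-triviality from retract rationality. In our situation the variety is rigid and the whole motive of $BG$ has to be controlled, and we work with torsors rather than with a model of $V/G$.

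Say that a $G$-torsor $\xi$ over a field $K$ \emph{deforms to the trivial torsor} if there is a $G$-torsor over an open subscheme of $\P^1_K$ containing $0$ and $\infty$, whose fiber at $0$ is $\xi$ and whose fiber at $\infty$ is trivial. The group in Theorem \ref{main} is a power of the following group.

\begin{thm}\label{G0}
There exists a solvable group $G_0$, of order $2^a3^b$, such that:
\begin{enumerate}[label=(\alph*)]
\item $BG_0$ is mixed Tate;
\item $\set{BG_0}^N=1$ in $K_0(\on{Stacks}_\C)$ for some $N\geq 1$;
\item some $G_0$-torsor over a field containing $\C$ does not deform to the trivial torsor.
\end{enumerate}
\end{thm}

The main ingredient is the obstruction which gives (c). A $G_0$-torsor determines two quadratic characters $\psi_1,\psi_2$, cubic characters $\chi_1,\dots,\chi_m$, and four symbols $y_1,\dots,y_4$ modulo $3$. Given a torsor over $K(t)$, we reduce these data modulo a $3$-adic Gauss norm, and obtain classes over a rational function field $k(\tau)$ of characteristic $3$. The group is designed so that the following three things happen.
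\begin{enumerate}
\item If the quaternion algebra $(\psi_1,\psi_2)$ has non-split reduction, then the $\chi_i$ reduce to cubes.
\item If the $\chi_i$ reduce to cubes, then the reductions of the $y_j$ are constant.
\item At a point where the reduction of $\psi_1$ or $\psi_2$ ramifies, two of the $y_j$ vanish. For suitable constant $y_j$ this is impossible, because a simple field extension kills at most one differential. Hence the reductions of $\psi_1,\psi_2$ are constant.
\end{enumerate}
Thus the $2$-primary and the $3$-primary data keep each other from varying. The argument breaks down after a suitable extension of degree a power of $2$, and also after one of degree a power of $3$. This is why invariants with transfers do not see it.

Several earlier ideas enter the proof. Step (2) rests on a finite version of the theory of rigid elements and commuting pairs \cite{ware,bt,topaz}; the idea of encoding an unramified class by finitely many relations in a finite group is due to Bogomolov and Tschinkel \cite{bt}. Steps (1) and (3) are in the spirit of Florence's homogeneous spaces with a zero-cycle of degree one and no rational point \cite{florence}. Differential forms in characteristic $p$ were applied to complex varieties by Koll\'ar \cite{kollar}, Bloch and Esnault \cite{be}, and Totaro \cite{totaro-hyp}. The use of tori and of the Burnside ring in $K_0(\on{Stacks})$ follows \cite{scavia-group}.

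We do not decide whether (vi) implies (iii) in general, nor whether the group in Theorem \ref{main} can be a $p$-group. Our obstruction is available only in characteristic zero.

The paper is organized as follows. Sections \ref{prelim} and \ref{valued} contain preliminaries on stacks, torsors and valued fields. The group $G_0$ is defined in Section \ref{construction}. Parts (a), (b) and (c) of Theorem \ref{G0} are proved in Sections \ref{sec-mt}, \ref{sec-class} and \ref{sec-obstruction}, respectively, and Theorem \ref{main} is deduced at the end of Section \ref{sec-obstruction}.

\subsection*{Notation}
Varieties and stacks are over $\C$, and we identify $\mu_n$ with $\Z/n$. For a field $K$, we write $K^*/n$ for $K^*/K^{*n}$, and $K_*(K)$ for Milnor $K$-theory, with symbols $\set{a,b}$. We let $Q\subset T\subset\on{SL}_2(\C)$ be the quaternion group of order $8$ and the binary tetrahedral group. Thus $Q/{\pm1}=(\Z/2)^2$, $T/{\pm1}=A_4$ and $T/Q=\Z/3$. We let $U\subset \on{SL}_3(\C)$ be the Heisenberg group of order $27$ and exponent $3$, and we let $(\alpha,\beta):U\to(\Z/3)^2$ be its abelianization.

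\section{Preliminaries}\label{prelim}

\subsection{Mixed Tate stacks}
We only consider stacks $[Y/\Gamma]$ with $Y$ quasi-projective and $\Gamma$ finite. Such a stack is \emph{mixed Tate} if its motive with compact support belongs to the localizing subcategory of $\on{DM}(\C;\Z)$ generated by the motives $\Z(j)$. This subcategory is closed under direct summands. We use the following facts from \cite[Section 8]{totaro}.
\begin{itemize}
\item If $\mc Y\subset\mc X$ is closed and two of $\mc X$, $\mc Y$, $\mc X\setminus\mc Y$ are mixed Tate, so is the third.
\item If $\mc X'\to\mc X$ is a vector bundle or a $\on{GL}_n$-torsor, then $\mc X'$ is mixed Tate if and only if $\mc X$ is.
\end{itemize}
In particular, if $\Gamma\subset\on{GL}_n$, then $[Y/\Gamma]$ is mixed Tate if and only if the scheme $(Y\times \on{GL}_n)/\Gamma$ is. Two more facts therefore follow from the case of schemes. A product of mixed Tate stacks is mixed Tate, and the projectivization of a non-zero vector bundle is mixed Tate if and only if its base is.

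\subsection{The Grothendieck ring of stacks}
We write $R:=K_0(\on{Stacks}_\C)$ and $R_\Q:=R\otimes\Q$. The group $R$ is generated by the classes $\set{\mc X}$ of stacks of finite type with affine stabilizers. The relations are the scissor relations, and $\set{\mc E}=\set{\A^r\times\mc X}$ for every vector bundle $\mc E\to\mc X$ of rank $r$. The class $\L=\set{\A^1}$ and the elements $\L^n-1$, $n\geq1$, are invertible in $R$, and a $\G_m$-torsor over $\mc X$ has class $(\L-1)\set{\mc X}$; see \cite{ekedahl-stacks}. It follows that $\set{BA}=1$ for every finite abelian group $A$.

\subsection{Torsors and symbols}\label{torsors}
Let $K$ be a field containing $\C$. A $\Gamma$-torsor over $K$ and a character $\Gamma\to\Z/n$ determine a class in $K^*/n$. We identify $\on{Br}(K)[n]$ with $K_2(K)/n$ by the Merkurjev--Suslin theorem; see \cite{gs}. The following facts are standard.

A pair $(a,b)\in(K^*/2)^2$ lifts to a $Q$-torsor, and a pair $(a,b)\in (K^*/3)^2$ lifts to a $U$-torsor, if and only if the symbol $\set{a,b}$ vanishes modulo $2$, respectively modulo $3$. Indeed, up to sign this symbol is the obstruction class.

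An $A_4$-torsor has a class in $\on{Br}(K)[2]$, the obstruction to lifting it to $T$. Suppose that its cubic character defines a field $L$, with $\on{Gal}(L/K)=\ang\sigma$. Then over $L$ the torsor is given by a pair $(a,b)\in(L^*/2)^2$, its class becomes $\set{a,b}$, and $\sigma$ permutes $a,b,ab$ cyclically.

A torsor under $U\wr\Z/2=(U\times U)\rtimes\Z/2$ is the same as a quadratic \'etale algebra $L$ together with a $U$-torsor over $L$. Define cubic characters of $U\wr \Z/2$ by
\[\eta_1((h,h')\epsilon)=\alpha(h)+\alpha(h'),\qquad \eta_2((h,h')\epsilon)=\beta(h)+\beta(h').\]
If the $U$-torsor lifts $(a,b)\in(L^*/3)^2$, the classes attached to $\eta_1$ and $\eta_2$ are $N_{L/K}(a)$ and $N_{L/K}(b)$.

Recall that a variety is \emph{retract rational} if the identity of some dense open subset factors through an open subset of an affine space. Stably rational varieties are retract rational.

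\begin{lemma}\label{deform}
Let $V$ be a faithful representation of a finite group $G$. If $V/G$ is retract rational, then every $G$-torsor over every field $K\supset\C$ deforms to the trivial torsor.
\end{lemma}

\begin{proof}
Choose a dense open $X\subset V/G$ over which $V\to V/G$ is a torsor, and a factorization $X\to X'\to X$ of the identity with $X'$ open in an affine space. By Hilbert's Theorem 90, and because $K$ is infinite, every $G$-torsor over $K$ is the fiber at some point of $X(K)$. Choose such points for the given torsor and for the trivial one. Join their images in $X'(K)$ by a line, and pull the torsor back to the intersection of this line with $X'$.
\end{proof}

\section{Preliminaries on valued fields}\label{valued}

Fix an absolute value $|\cdot|:\C\to\mathbb R_{\geq0}$ extending the $3$-adic absolute value of $\Q$. Its value group $|\C^*|$ is divisible, and its residue field is algebraically closed of characteristic $3$. By a \emph{valued field} we mean a field $K\supset \C$ with an extension of $|\cdot|$ such that $|K^*|=|\C^*|$. A finite extension of a valued field, with any extension of the absolute value, is again a valued field. In this section $n\in\set{2,3}$. In all the fields below, $-1$ is an $n$-th power.

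\subsection{Reduction}
Let $K$ be a valued field with residue field $k$. For $f\in K^*$, choose $c\in\C^*$ such that $|cf|=1$, and let $r(f)\in k^*/n$ be the class of the residue of $cf$. It does not depend on $c$.

\begin{lemma}\label{reduction}
The map $r$ extends to a ring homomorphism $r:K_*(K)/n\to K_*(k)/n$, which is compatible with isometric embeddings of valued fields over $\C$.
\end{lemma}

\begin{proof}
We must show that $\set{r(f),r(1-f)}=0$. If $|f|=|1-f|=1$, this is a Steinberg relation in $k$. If $|f|<1$ or $|1-f|<1$, one of the entries is trivial. If $|f|>1$ the two entries are equal, and $\set{a,a}=\set{a,-1}=0$.
\end{proof}

\subsection{Specialization}
Let $v$ be a discrete valuation of a field $E$, with uniformizer $\pi$ and residue field $\kappa$. Sending $f$ to the residue of $f\pi^{-v(f)}$ defines a ring homomorphism $s_\pi:K_*(E)/n\to K_*(\kappa)/n$. Up to a sign convention, the tame symbol modulo $n$ is
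\[\partial_v\set{f,g}=s_\pi(g)^{v(f)}s_\pi(f)^{-v(g)}\in\kappa^*/n.\]
For $E=k(\tau)$ we put $s_0:=s_\tau$ and $s_\infty:=s_{1/\tau}$. A class in $K_*(k(\tau))/n$ is \emph{constant} if it comes from $k$. By Milnor's split exact sequence \cite[Section 2]{milnor}, a class is constant if and only if its residues at all closed points of $\A^1_k$ vanish.

\subsection{Gauss norms}
Let $K$ be a valued field with residue field $k$, and let $\rho=|c|$ with $c\in\C^*$. The Gauss norm $|\sum a_it^i|_\rho=\max|a_i|\rho^i$ makes $K(t)$ a valued field. Its residue field is $k(\tau)$, where $\tau$ is the residue of $t/c$. We denote its reduction map by $r_\rho$.

\begin{lemma}\label{gauss}
Consider finitely many classes in $K(t)^*/n$ which are unramified at $0$ and $\infty$. There exist $\rho_1<\dots<\rho_d$ in $|\C^*|$, with $d\geq 1$, such that each of these classes $f$ satisfies
\[r(f(0))=s_0r_{\rho_1}(f),\qquad s_\infty r_{\rho_e}(f)=s_0r_{\rho_{e+1}}(f)\ \ (1\leq e<d),\qquad s_\infty r_{\rho_d}(f)=r(f(\infty)).\]
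The integer $n$ may depend on the class.
\end{lemma}

\begin{proof}
Represent $f$ by a polynomial $\sum a_it^i$. Then $f(0)$ and $f(\infty)$ are the classes of its lowest and highest non-zero coefficients. Let $i^-(\rho)$ and $i^+(\rho)$ be the least and the greatest index at which $|a_i|\rho^i$ is maximal. We have $s_0r_\rho(f)=r(a_{i^-(\rho)})$ and $s_\infty r_\rho(f)=r(a_{i^+(\rho)})$.

There are finitely many $\rho>0$ with $i^-(\rho)\neq i^+(\rho)$, and they belong to the divisible group $|\C^*|$. Choose $\set{\rho_1,\dots,\rho_d}$ containing these values for all of our polynomials. Then $i^-(\rho_1)$ is the lowest index, $i^+(\rho_e)=i^-(\rho_{e+1})$, and $i^+(\rho_d)$ is the degree.
\end{proof}

\subsection{Simple extensions}
If $k$ has characteristic $3$, the map $a\mapsto da/a$ extends to a ring homomorphism $\on{dlog}:K_*(k)/3\to\Omega^*_k$, where $\Omega^*_k$ is the algebra of absolute differential forms.

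\begin{lemma}\label{simple}
Let $k$ have characteristic $3$, and let $y,y'\in K_2(k)/3$ be symbols such that $\on{dlog}(yy')\neq0$. If $\kappa$ is the residue field of a closed point of $\A^1_k$, then $y$ and $y'$ do not both vanish in $K_2(\kappa)/3$.
\end{lemma}

\begin{proof}
Write $y=\set{a,b}$ and $y'=\set{a',b'}$. Then $da,db,da',db'$ are linearly independent in $\Omega^1_k$. If both symbols vanish over $\kappa$, then $da\wedge db=da'\wedge db'=0$ in $\Omega^2_\kappa$, so the kernel of $\Omega^1_k\otimes_k\kappa\to\Omega^1_\kappa$ has dimension at least $2$. On the other hand, if $\kappa=k[\tau]/(h)$, then $\Omega^1_\kappa$ is the quotient of $(\Omega^1_k\otimes_k\kappa)\oplus\kappa\, d\tau$ by the single element $dh$. Hence the kernel has dimension at most $1$.
\end{proof}

\section{The group $G_0$}\label{construction}

\subsection{A finite set of Steinberg relations}
Let $F_0=\C(x_1,w_1,x_2,w_2)$ be the function field of the product of the two curves
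\begin{equation}\label{curve}
x_i\,w_i^2(1-w_i)=(1-x_i)^2\qquad(i=1,2).
\end{equation}
These curves are irreducible, since the discriminant of \eqref{curve} with respect to $x_i$ has a simple zero at $w_i=1$. The field $F_0$ has the automorphisms $x_i\mapsto 1/x_i$, and the automorphism exchanging the two indices. The equation is chosen so that the value of $x_i$ is divisible by $3$ under every valuation. The next lemma expresses this by finitely many conditions.

\begin{lemma}\label{certificate}
There is a finite set $\Sigma\subset F_0\setminus\set{0,1}$ with the following property. Let $\Psi:F_0^*\to\F_3^2$ be a homomorphism such that $\Psi(u)$ and $\Psi(1-u)$ are linearly dependent for every $u\in\Sigma$. Then $\Psi(x_1)$ and $\Psi(x_2)$ are linearly dependent.
\end{lemma}

\begin{proof}
The group $\on{Hom}(F_0^*,\F_3^2)$ is compact, and each dependence condition defines an open and closed subset of it. We may therefore assume that $\Psi(u)$ and $\Psi(1-u)$ are dependent for all $u\neq0,1$. Since $\Psi(-1)=0$, this implies:
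\begin{center}
if $\Psi(f)\neq\Psi(g)$, then $\Psi(f\pm g)$ lies on the affine line through $\Psi(f)$ and $\Psi(g)$.
\end{center}
If $\Psi(u)\neq0$, call $u$ \emph{small}, \emph{large} or \emph{neutral} according as $\Psi(1-u)$ is $0$, $\Psi(u)$ or $-\Psi(u)$. Inversion exchanges small and large elements, and preserves neutral ones. Let $u,v$ be such that $\Psi(u),\Psi(v)$ are independent. We have three rules.

(R1) \emph{$u$ and $v$ are not both neutral.} Otherwise, since $(1-u)-v=(1-v)-u$, the line through $-\Psi(u)$ and $\Psi(v)$ would meet the line through $-\Psi(v)$ and $\Psi(u)$. These lines are parallel and distinct.

(R2) \emph{If $u$ is not large and $v$ is small, then $uv$ is small.} Indeed, $1-uv=(1-u)+u(1-v)$ shows that $\Psi(1-uv)\in\F_3\Psi(u)\cap\F_3\Psi(uv)=0$.

(R3) \emph{If $u$ and $v$ are small, so are $u(1-v)$ and $u/(1-v)$.} Indeed, the image of $1-u(1-v)=(1-u)+uv$ lies in $\F_3\Psi(u)\cap\F_3\Psi(uv)=0$. The image of $(1-v)-u=(1-u)-v$ lies in $\F_3\Psi(u)\cap\F_3\Psi(v)=0$.

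Suppose that $\Psi(x_1)$ and $\Psi(x_2)$ are independent. We claim that, after composing $\Psi$ with an automorphism of $F_0$, the element $x:=x_1$ satisfies the following:
\begin{itemize}
\item $x$ is small, and no neutral element has its image in $\F_3\Psi(x)$;
\item there is an element $z$, not large, such that $\Psi(z)\notin\F_3\Psi(x)$ and $x/z$ is small.
\end{itemize}
If there is a neutral element $z$, then by (R1) all neutral elements have their image in $\F_3\Psi(z)$. We may assume that $\Psi(x_1)\notin\F_3\Psi(z)$ and that $x_1$ is small, and then $x_1/z$ is small by (R2). If there is no neutral element, we may assume that $x_1$, $x_2$ and $x_1/x_2$ are small, and we take $z=x_2$. This proves the claim.

By (R3), the element $f:=(x/z)(1-x)^{-2}$ is small. Put $w:=w_1$. By \eqref{curve},
\[1/f=zw^2(1-w),\qquad 2\Psi(w)+\Psi(1-w)=-\Psi(x)\neq0.\]
In particular $\Psi(w)$ and $\Psi(1-w)$ belong to $\F_3\Psi(x)$. If $\Psi(w)\neq0$, then $w$ is neither neutral nor large, so it is small. If $\Psi(w)=0$, then $1-w$ is small. In both cases $w^2(1-w)$ equals $v^2(1-v)$ or $v(1-v)^2$, where $v$ is small and $\Psi(v)\in\F_3\Psi(x)$. By (R2) and (R3), $1/f$ is small. This is a contradiction, since $f$ is small.
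\end{proof}

\subsection{The construction}
Fix $\Sigma$ as in Lemma \ref{certificate}, and let
\[D:=(U\wr\Z/2)\times U^\Sigma.\]
The group $D$ has a quadratic character $\epsilon$. It also has linearly independent cubic characters $\eta_1,\eta_2$ and $\alpha_u,\beta_u$ for $u\in\Sigma$. Let $X$ be their span, and define a linear map
\[\lambda:X\to F_0^*/3,\qquad \eta_i\mapsto x_i,\quad\alpha_u\mapsto u,\quad\beta_u\mapsto1-u.\]
Choose a basis of $\ker\lambda$, and set $m:=4\dim\ker\lambda$ and $\Delta:=(\Z/2)^2\times(\Z/3)^m$. Define
\begin{align*}
G_2&:=(Q\times T^m)/{\pm1},\\
G_3&:=\set{(d_1,d_2,d_3,d_4)\in D^4:\ \epsilon(d_1)=\epsilon(d_2),\ \epsilon(d_3)=\epsilon(d_4)},
\end{align*}
where $\pm1$ is embedded diagonally. The maps $Q\to(\Z/2)^2$ and $T\to\Z/3$ give a surjection $G_2\to\Delta$, whose kernel is a $2$-group. The characters $\epsilon(d_1),\epsilon(d_3)$, together with the basis of $\ker\lambda$ on each of the four factors, give a surjection $G_3\to\Delta$, whose kernel is a $3$-group.

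\begin{defin}
We let $G_0:=G_2\times_\Delta G_3$.
\end{defin}

The group $G_0$ is solvable. The projection $G_0\to G_2$ is surjective and its kernel is a $3$-group, while $G_0\to G_3$ is surjective and its kernel is a $2$-group. Therefore the Sylow subgroups of $G_0$ are
\begin{equation}\label{sylow}
S_2\cong Q^{m+1}/{\pm1},\qquad S_3\cong U^{4|\Sigma|+8}.
\end{equation}

\subsection{The classes attached to a torsor}\label{classes}
Let $\xi$ be a $G_0$-torsor over a field $K\supset\C$. The induced $\Delta$-torsor consists of classes
\[\psi_1,\psi_2\in K^*/2,\qquad\chi_1,\dots,\chi_m\in K^*/3.\]
The group $G_2$ is a central extension of $(\Z/2)^2\times A_4^m$ by $\set{\pm1}^{m+1}/{\pm1}$. Hence a $((\Z/2)^2\times A_4^m)$-torsor lifts to $G_2$ if and only if its $m+1$ Brauer classes are equal. In particular:
\begin{enumerate}[label=(C\arabic*)]
\item each $\chi_i$ is the cubic character of an $A_4$-torsor whose class is $\set{\psi_1,\psi_2}$.
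\end{enumerate}
For $1\leq j\leq 4$, the $j$-th $D$-torsor induced by $\xi$ gives a linear map $c_j:X\to K^*/3$. Its quadratic character is $\psi_1$ for $j=1,2$ and $\psi_2$ for $j=3,4$. By construction:
\begin{enumerate}[label=(C\arabic*),start=2]
\item $c_j(\ker\lambda)$ is contained in the span of the $\chi_i$, and $\set{c_j(\alpha_u),c_j(\beta_u)}=0$ for every $u\in\Sigma$.
\end{enumerate}
Finally, we set
\[y_j:=\set{c_j(\eta_1),c_j(\eta_2)}\in K_2(K)/3.\]

\section{Proof of Theorem \ref{G0}(a)}\label{sec-mt}

We first set up some geometry which will also serve in Section \ref{sec-class}. Let $J$ be $Q$ or $T$, let $e\geq0$, and put
\begin{equation}\label{gammas}
\widetilde\Gamma:=Q\times J^e,\qquad\Gamma:=\widetilde\Gamma/{\pm1},\qquad\Gamma':=(\widetilde\Gamma\times J)/{\pm1}.
\end{equation}
Let $\widetilde\Gamma$ act on $W:=\C^2$ through its first factor. Then $\Gamma$ acts, through $Q/{\pm1}$, on $C:=\P(W)$ and on $Y_J:=\on{PGL}(W)/(J/{\pm1})$. The group $\Gamma'$ acts on $\on{End}(W)$ by $(g,h)\cdot f=gfh^{-1}$. We have $\on{End}(W)\setminus0=\on{GL}(W)\sqcup Z$, where $Z$ is the locus of rank one. There are three evident $\G_m$-torsors:
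\begin{equation}\label{three}
\begin{gathered}
{[(W\setminus0)/\widetilde\Gamma]}\to[C/\Gamma],\qquad [\on{GL}(W)/\Gamma']\to[Y_J/\Gamma],\\
[(W\setminus0)/\widetilde\Gamma]\times[(W^\vee\setminus0)/J]\to[Z/\Gamma'].
\end{gathered}
\end{equation}
In each case the structure group is $\G_m/{\pm1}\cong\G_m$.

\begin{prop}\label{mt-2}
The stack $B(Q^{e+1}/{\pm1})$ is mixed Tate for every $e\geq0$.
\end{prop}

\begin{proof}
We argue by induction on $e$. For $e=0$ the group is $(\Z/2)^2$, and $B(\Z/2)$ is mixed Tate because $\G_m$ is a $\G_m$-torsor over it. Now take $J=Q$ in \eqref{gammas} and assume that $B\Gamma$ is mixed Tate. We show that $B\Gamma'$ is mixed Tate.

Groups of order $p^3$ have mixed Tate classifying stacks \cite[Theorem 3.1]{padurariu}, so $BQ$ and $B\widetilde\Gamma$ are mixed Tate. By \eqref{three}, so are $[C/\Gamma]$ and $[Z/\Gamma']$.

Identify $C$ with the conic of isotropic lines in $\mathfrak{sl}(W)$. Let $\cl Y$ be the variety of pairs $(\ell,\ell')$ of orthogonal lines in $\mathfrak{sl}(W)$. The stack $[\cl Y/\Gamma]$ is a tower of projective bundles over $B\Gamma$, so it is mixed Tate. The variety $Y_Q$ is the open subset of $\cl Y$ where $\ell$ and $\ell'$ are anisotropic. Its complement is the union of two projective bundles over $C$, which meet in a copy of $C$. Hence $[Y_Q/\Gamma]$ is mixed Tate, and by \eqref{three} so is $[\on{GL}(W)/\Gamma']$.

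It follows that $[(\on{End}(W)\setminus0)/\Gamma']$ is mixed Tate. This is a $\G_m$-torsor over a projective bundle over $B\Gamma'$, so $B\Gamma'$ is mixed Tate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G0}(a)]
By \eqref{sylow}, Proposition \ref{mt-2} and \cite[Theorem 3.1]{padurariu}, the stacks $BS_2$ and $BS_3$ are mixed Tate. Embed $G_0$ in some $\on{GL}_n$. The finite \'etale maps $\on{GL}_n/S_p\to\on{GL}_n/G_0$, for $p=2,3$, have coprime degrees. Pullback and pushforward therefore exhibit $M^c(\on{GL}_n/G_0)$ as a direct summand of the mixed Tate motive $M^c(\on{GL}_n/S_2)\oplus M^c(\on{GL}_n/S_3)$. Thus $\on{GL}_n/G_0$, and hence $BG_0$, is mixed Tate.
\end{proof}

\section{Proof of Theorem \ref{G0}(b)}\label{sec-class}

We show that $\set{BG_2}=\set{BG_3}=1$, deduce that $\set{BG_0}-1$ is torsion, and conclude by showing that torsion elements of $R$ are nilpotent.

\subsection{Cyclic powers}
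Part (b) of the next lemma adapts the classical proof that torsion elements of a $\lambda$-ring are nilpotent.

\begin{lemma}\label{power}
\begin{enumerate}[label=(\alph*)]
\item For every prime $p$ there is a map $\Pi_p:R\to R$ such that $\Pi_p(\set{\mc X})=\set{[\mc X^p/(\Z/p)]}$ and
\[\Pi_p(a+b)=\Pi_p(a)+\Pi_p(b)+\gamma(a,b),\]
where $\gamma(s,t):=((s+t)^p-s^p-t^p)/p\in\Z[s,t]$.
\item If $a\in R$ is a torsion element, then $a$ is nilpotent and $(1+a)^N=1$ for some $N\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The rule $(a,a')+(b,b')=(a+b,a'+b'+\gamma(a,b))$ makes $R\times R$ an abelian group. It suffices to check that $\mc X\mapsto(\set{\mc X},\set{[\mc X^p/(\Z/p)]})$ respects the defining relations of $R$. If $\mc Y\subset\mc X$ is closed with complement $\mc U$, then $\mc X^p$ is stratified by products of copies of $\mc Y$ and $\mc U$, and $\Z/p$ freely permutes the strata other than $\mc Y^p$ and $\mc U^p$. This gives the scissor relation. If $\mc E\to\mc X$ is a vector bundle of rank $r$, then $[\mc E^p/(\Z/p)]$ is a vector bundle of rank $rp$ over $[\mc X^p/(\Z/p)]$, so its class depends only on $\mc X$ and $r$. This gives the other relation.

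(b) By (a), $\Pi_p(na)=n\Pi_p(a)+\frac{n^p-n}{p}a^p$ for $n\geq0$. Suppose that $p^ia=0$ with $i\geq1$. Taking $n=p^i$ and multiplying by $a$, we get $p^{i-1}a^{p+1}=0$. By induction on $i$, the element $a$ is nilpotent. An arbitrary torsion element $a$ is a sum of such elements, so it is nilpotent. Then $a\Z[a]$ is finite, and $1+a\Z[a]$ is a finite group.
\end{proof}

\subsection{The classes of $BG_2$ and $BG_3$}
The following lemma is a special case of \cite[Theorem 2.4]{martino}; we include the short proof.

\begin{lemma}\label{small}
We have $\set{BQ}=\set{BT}=\set{BU}=1$ in $R$.
\end{lemma}

\begin{proof}
Let $J$ be $Q$ or $T$. It acts freely on $W\setminus0$. Over each stratum of a suitable stratification, $(W\setminus0)/J\to\P(W)/J\cong\P^1$ is a torsor under a quotient of $\G_m$ by a finite group. Hence $(\L^2-1)\set{BJ}=(\L-1)(\L+1)$.

Write $U=A\rtimes\Z/3$, where $A$ is diagonal and $\Z/3$ permutes the coordinates of $\A^3$. We compare $[(\A^3\setminus0)/U]$ with $[(\A^3\setminus0)/(\Z/3)]$. For $i=1,2$, the locus with exactly $i$ non-zero coordinates has class $(\L-1)^i$ in both stacks. The map
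\[(t_1,t_2,t_3)\mapsto(t_1t_2t_3,\ [t_1/t_2:t_2/t_3:t_3/t_1])\]
identifies $\G_m^3/A$ with $\G_m\times(\G_m^3/\G_m)$, equivariantly for $\Z/3$. So both open strata are $\G_m$-torsors over $[(\G_m^3/\G_m)/(\Z/3)]$. It follows that $(\L^3-1)\set{BU}=(\L^3-1)\set{B(\Z/3)}$.
\end{proof}

\begin{prop}\label{classes-23}
We have $\set{BG_2}=\set{BG_3}=1$ in $R$.
\end{prop}

\begin{proof}
We have $G_3\cong(U^2\wr\Z/2)^2\times U^{4|\Sigma|}$. By Lemmas \ref{power}(a) and \ref{small},
\[\set{B(U^2\wr\Z/2)}=\Pi_2(\set{BU}^2)=\Pi_2(1)=\set{B(\Z/2)}=1.\]
Thus $\set{BG_3}=1$.

For $G_2$, take $J=T$ in \eqref{gammas}. For $e=0$ the group $\Gamma$ is abelian. By induction on $e$, it suffices to show that $\set{B\Gamma}=1$ implies $\set{B\Gamma'}=1$. Since $\set{B\widetilde\Gamma}=\set{BT}=1$, the torsors \eqref{three} give
\[\set{[C/\Gamma]}=\L+1,\qquad\set{[Z/\Gamma']}=(\L^2-1)(\L+1).\]

Let $\cl Y\subset\P(\on{Sym}^4W)$ be the smooth quadric defined by the quadratic invariant of binary quartics. It consists of three $\on{PGL}(W)$-orbits. The open orbit, formed by the equianharmonic quartics, is $Y_T$. The other two consist of the quartics $\ell^3\ell'$ and $\ell^4$; they are isomorphic to the complement of the diagonal in $C\times C$ and to $C$. The projection $C\times C\to C$ is the projectivization of the $\Gamma$-equivariant bundle $W\otimes\mc O(1)$. Hence
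\[\set{[Y_T/\Gamma]}=\set{[\cl Y/\Gamma]}-(\L+1)^2.\]
As a representation of $Q/{\pm1}$, the space $\on{Sym}^4W$ is the sum of two trivial characters and of the three non-trivial ones. So it is isomorphic to $\C^2\oplus\mathfrak{sl}(W)$, in such a way that $\cl Y$ has equation $uv=q(y)$, where $q$ defines the conic $C$. The locus $u\neq0$ is the vector space $\mathfrak{sl}(W)$. The locus $u=0$ is the union of a point and a line bundle over $C$. Therefore $\set{[\cl Y/\Gamma]}=\L^3+1+\L(\L+1)$, and $\set{[Y_T/\Gamma]}=\L^3-\L$. Using \eqref{three} once more,
\[(\L^4-1)\set{B\Gamma'}=(\L-1)(\L^3-\L)+(\L^2-1)(\L+1)=\L^4-1.\qedhere\]
\end{proof}

\subsection{Separating the primes}
For finite groups $H$, define $j(H)\in R_\Q$ recursively by
\begin{equation}\label{def-j}
|H|\set{BH}=\sum_{H'\subseteq H}j(H').
\end{equation}
Equivalently, $j(H)=\sum_{H'}\mu(H',H)|H'|\set{BH'}$, where $\mu$ is the M\"obius function of the lattice of subgroups. If $H$ is cyclic, $j(H)$ is the number of generators of $H$. If $H_1$ and $H_2$ have coprime orders, then $j(H_1\times H_2)=j(H_1)j(H_2)$.

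A finite group is \emph{$p$-hypoelementary} if it has the form $P\rtimes A$, where $P$ is a $p$-group and $A$ is cyclic of order prime to $p$. We use two classical theorems. By Conlon's theorem \cite{conlon}, \cite[\S81]{cr}, two finite $H$-sets with the same number of fixed points under every $p$-hypoelementary subgroup have isomorphic permutation modules over $\Z_p$. By the theory of genera \cite{jacobinski}, if two $\Z[H]$-lattices $M,M'$ are isomorphic over $\Z_p$ for every $p$, then $M^{\oplus n}\cong M'^{\oplus n}$ for some $n\geq1$.

\begin{lemma}\label{hypo}
If $H$ is not $p$-hypoelementary for any prime $p$, then $j(H)=0$.
\end{lemma}

\begin{proof}
For the moment let $H$ be any finite group. Consider the virtual $H$-set $\theta:=\sum_{H'}\mu(H',H)|H'|\,[H/H']$. It has $|H|$ fixed points under $H$, and its restriction to every proper subgroup is zero \cite{gluck}. For an $H$-variety $Y$, put $\ang Y:=\set{[(\theta\times Y)/H]}\in R_\Q$. This is additive in $Y$, and it vanishes if $Y$ is induced from a proper subgroup. Moreover $\ang{\A^S}=\L^{|S|}j(H)$ for every finite $H$-set $S$.

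Stratify $\A^S$ by the support of a vector. The supports which are not $H$-stable contribute induced varieties, so $\L^{|S|}j(H)=\sum_{S_0}\ang{\G_m^{S_0}}$, the sum being over the $H$-stable subsets $S_0\subseteq S$. By inclusion--exclusion,
\begin{equation}\label{torus}
\ang{\G_m^S}=f_S(\L)j(H),\qquad f_S(t):=\prod_{O\in S/H}(t^{|O|}-1).
\end{equation}

Now let $H$ be as in the statement. By the two theorems above, a positive multiple of $\theta$ can be written as $[S]-[S']$ with $\Z[S]\cong\Z[S']$. The polynomial $f_S$ determines the sizes of the orbits of $S$, and $S$ and $S'$ have different numbers of fixed points. Hence $g:=f_S-f_{S'}$ is not zero.

Let $\ell$ be a prime not dividing $|H|$. The tori $\G_m^{S\times\Z/\ell}$ and $\G_m^{S'\times\Z/\ell}$ are isomorphic as $(H\times\Z/\ell)$-varieties. Applying \eqref{torus} to this group, we get $(\ell-1)g(\L^\ell)j(H)=0$. So $j(H)$ is killed by $h(\L)$, where $h\in\Q[t]$ is the greatest common divisor of all the $g(t^\ell)$. If $\zeta$ is a root of $h$, then $\zeta^\ell$ is a root of $g$ for infinitely many $\ell$, so $\zeta$ is zero or a root of unity. Therefore $h(\L)$ is invertible in $R_\Q$, and $j(H)=0$.
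\end{proof}

For a finite group $G$ and a prime $p$, set
\[b_p(G):=\frac1{|G|}\sum_{H}j(H),\]
where $H$ runs over the $p$-hypoelementary subgroups of $G$.

\begin{lemma}\label{quotient}
If $N$ is a normal subgroup of $G$ of order prime to $p$, then $b_p(G)=b_p(G/N)$.
\end{lemma}

\begin{proof}
Let $P$ be a $p$-group. For $c\in\on{Aut}(P)$ of order prime to $p$, define $u(P,c)\in R_\Q$, depending only on the subgroup generated by $c$, by the recursion
\begin{equation}\label{def-u}
\sum_{c\in A}u(P,c)=|A|\set{B(P\rtimes A)},
\end{equation}
where $A$ runs over the cyclic subgroups of $\on{Aut}(P)$ of order prime to $p$.

Formula \eqref{def-u} remains true when a cyclic group $A$ of order prime to $p$ acts on $P$ with a kernel $A_0$. To see this, let $P\rtimes A$ act on $\G_m$ through a faithful character of $A$. Then $[\G_m/(P\rtimes A)]$ is a $\G_m$-torsor over both $B(P\rtimes A)$ and $B(P\rtimes(A/A_0))$, so these two stacks have the same class.

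Next define $v(P,c)$ by the recursion $|P^c|\,u(P,c)=\sum_{P'}v(P',c)$, where $P'$ runs over the $c$-stable subgroups of $P$. By a \emph{pair} in a finite group we mean a $p$-subgroup $P'$ together with an element $c$, of order prime to $p$, which normalizes it. The value $v(P',c)$ depends only on $P'$ and on the automorphism induced by $c$.

Let $H=P\rtimes A$ be $p$-hypoelementary and let $c\in A$. By the Schur--Zassenhaus theorem, the elements of $Pc$ of order prime to $p$ are the $|P:P^c|$ conjugates of $c$ under $P$. Hence the sum of $v$ over all pairs in $H$ is
\[\sum_{c\in A}|P:P^c|\,|P^c|\,u(P,c)=|H|\set{BH}.\]
Comparing with \eqref{def-j}, we see by induction that $j(H)$ is the sum of $v$ over the pairs which generate $H$. Consequently $|G|\,b_p(G)$ is the sum of $v$ over all pairs in $G$.

A pair in $G$ and its image in $G/N$ have the same value of $v$. It remains to show that every pair $(\cl P,\cl c)$ in $G/N$ has exactly $|N|$ lifts. The lifts $P$ of $\cl P$ are the Sylow $p$-subgroups of its preimage, and there are $|N:N_N(P)|$ of them. For each one, the Frattini argument shows that $\cl c$ has $|N_N(P)|$ lifts normalizing $P$, and all of these have order prime to $p$.
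\end{proof}

\begin{proof}[Proof of Theorem \ref{G0}(b)]
Let $G$ be a group of order $2^a3^b$. A subgroup of $G$ is cyclic if and only if it is both $2$-hypoelementary and $3$-hypoelementary. For $p\geq5$, the $p$-hypoelementary subgroups are cyclic. The sum of $j(H)$ over the cyclic subgroups is $|G|$. By \eqref{def-j} and Lemma \ref{hypo},
\[\set{BG}=b_2(G)+b_3(G)-1\quad\text{in }R_\Q.\]
By Lemma \ref{quotient}, $b_3(G_2)=b_3((\Z/3)^m)=1$ and $b_2(G_3)=b_2((\Z/2)^2)=1$. Proposition \ref{classes-23} then gives $b_2(G_2)=b_3(G_3)=1$. By Lemma \ref{quotient} again, $b_2(G_0)=b_2(G_2)$ and $b_3(G_0)=b_3(G_3)$. Thus $\set{BG_0}=1$ in $R_\Q$, and we conclude by Lemma \ref{power}(b).
\end{proof}

\section{Proof of Theorem \ref{G0}(c) and of Theorem \ref{main}}\label{sec-obstruction}

Let $\xi$ be a $G_0$-torsor over a valued field with residue field $k$. With the notation of Section \ref{classes}, define
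\[I(\xi):=(r(\psi_1),r(\psi_2);\ r(y_1),\dots,r(y_4))\in(k^*/2)^2\times(K_2(k)/3)^4.\]

\begin{defin}
An element $(a_1,a_2;z_1,\dots,z_4)$ of $(k^*/2)^2\times(K_2(k)/3)^4$ is \emph{non-degenerate} if $\set{a_1,a_2}\neq0$ in $K_2(k)/2$, each $z_j$ is a symbol, and the forms $\on{dlog}(z_1z_2)$ and $\on{dlog}(z_3z_4)$ are not zero.
\end{defin}

\begin{prop}\label{rigidity}
Let $F$ be a valued field whose residue field is $k(\tau)$, where $k$ contains the residue field of $\C$. Let $\xi$ be a $G_0$-torsor over $F$. If $s_0I(\xi)$ is non-degenerate, then $I(\xi)$ is constant. In particular $s_\infty I(\xi)=s_0I(\xi)$.
\end{prop}

\begin{proof}
\emph{Step 1: $r(\chi_i)=1$ for every $i$.} Suppose that $r(\chi_i)\neq1$, and let $L:=F(\sqrt[3]{\chi_i})$, with Galois group $\ang\sigma$. Extend the absolute value to $L$. The residue field $\cl L$ contains a cube root of an element of $k(\tau)$ which is not a cube. Hence $\cl L$ is purely inseparable of degree $3$ over $k(\tau)$, and the extension of the absolute value is unique. So $\sigma$ is an isometry, and it acts trivially on $\cl L$.

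By (C1) and Section \ref{torsors}, there are $a,b\in L^*/2$ such that
\[a\cdot\sigma(a)\cdot\sigma^2(a)=1,\qquad\set{a,b}=\set{\psi_1,\psi_2}\in K_2(L)/2.\]
The first equation gives $r(a)^3=1$ in $\cl L^*/2$, that is, $r(a)=1$. By the second, $\set{r(\psi_1),r(\psi_2)}$ vanishes over $\cl L$. Since $[\cl L:k(\tau)]$ is odd, it vanishes over $k(\tau)$. Applying $s_0$, we contradict non-degeneracy.

\emph{Step 2: $r(y_j)$ is constant for every $j$.} By Step 1 and (C2), the map $r\circ c_j:X\to k(\tau)^*/3$ kills $\ker\lambda$. So $r\circ c_j=\varphi\circ\lambda$ for some linear map $\varphi:F_0^*/3\to k(\tau)^*/3$. By (C2) and Lemma \ref{reduction},
\[\set{\varphi(u),\varphi(1-u)}=0\quad(u\in\Sigma),\qquad r(y_j)=\set{\varphi(x_1),\varphi(x_2)}.\]
Let $\p$ be a closed point of $\A^1_k$, with valuation $v$, uniformizer $\pi$ and residue field $\kappa$. Let $g:\kappa^*/3\to\F_3$ be a linear form, and set
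\[\Psi:=(v\circ\varphi,\ g\circ s_\pi\circ\varphi):F_0^*\to\F_3^2.\]
The formula for the tame symbol shows that
\[g(\partial_v\set{\varphi(f),\varphi(f')})=\det(\Psi(f),\Psi(f'))\qquad(f,f'\in F_0^*).\]
Thus $\Psi$ satisfies the hypothesis of Lemma \ref{certificate}, and we obtain $g(\partial_vr(y_j))=0$. As $g$ and $\p$ are arbitrary, $r(y_j)$ is constant. It is therefore the image of $z_j:=s_0r(y_j)\in K_2(k)/3$.

\emph{Step 3: $r(\psi_1)$ and $r(\psi_2)$ are constant.} Suppose that $r(\psi_1)$ has odd valuation at a closed point $\p$ of $\A^1_k$, with residue field $\kappa$. Let $L:=F(\sqrt{\psi_1})$, with Galois group $\ang\sigma$. The absolute value extends uniquely to $L$, and the residue field is $\cl L=k(\tau)(\pi)$, where $\pi^2$ represents $r(\psi_1)$ and has valuation $1$ at $\p$. There is a unique place of $\cl L$ above $\p$. It has uniformizer $\pi$ and residue field $\kappa$. Since $\sigma(\pi)=\pm\pi$, the map $s_\pi:\cl L^*/3\to\kappa^*/3$ is $\sigma$-invariant.

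Let $j\in\set{1,2}$. By Section \ref{torsors}, there are $a,b\in L^*/3$ such that, over $L$,
\[\set{a,b}=0,\qquad c_j(\eta_1)=a\cdot\sigma(a),\qquad c_j(\eta_2)=b\cdot\sigma(b).\]
Put $s:=s_\pi\circ r$. Then
\[s(y_j)=\set{s(a)^2,s(b)^2}=4\,s(\set{a,b})=0\quad\text{in }K_2(\kappa)/3.\]
By Step 2, $s(y_j)$ is the image of $z_j$. So $z_1$ and $z_2$ both vanish over $\kappa$, which contradicts Lemma \ref{simple}. The same argument applies to $\psi_2$, with $j\in\set{3,4}$.
\end{proof}

\begin{prop}\label{existence}
There are a valued field $K$ and a $G_0$-torsor $\xi$ over $K$ such that $I(\xi)$ is non-degenerate.
\end{prop}

\begin{proof}
Let $K_1:=\C(\psi_1,\psi_2,p_1,q_1,\dots,p_4,q_4)$ be a rational function field, with the Gauss norm for which all variables have absolute value $1$. Its residue field $k_1$ is a rational function field in the residues of the variables, which we denote by the same letters. In particular $\set{\psi_1,\psi_2}\neq0$ in $K_2(k_1)/2$.

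Write $\psi_{(j)}:=\psi_1$ for $j=1,2$, and $\psi_{(j)}:=\psi_2$ for $j=3,4$. Put $a_j:=p_j+q_j\sqrt{\psi_{(j)}}$, and let
\[x_{1j}:=p_j^2-\psi_{(j)}q_j^2,\qquad x_{2j}:=(1-p_j)^2-\psi_{(j)}q_j^2\]
be the norms of $a_j$ and $1-a_j$. Modulo $d\psi_{(j)}$, the differentials $dx_{1j},dx_{2j}\in\Omega^1_{k_1}$ span the same plane as $dp_j,dq_j$. Hence the eight differentials $dx_{ij}$ are linearly independent.

For each $x=x_{ij}$, equation \eqref{curve} reads $w^3-w^2+(1-x)^2/x=0$. The constant term has absolute value $1$, so the reduction of this cubic is separable. It has an irreducible factor of odd degree, and by Hensel's lemma we can adjoin a root in such a way that the residue extension is the one defined by this factor. Doing so eight times, we obtain a finite valued extension $K$ of $K_1$ whose residue field $k$ is separable of odd degree over $k_1$. Over $k$, the symbol $\set{\psi_1,\psi_2}$ is still non-zero and the $dx_{ij}$ are still independent. For each $j$ there is a $\C$-embedding $\iota_j:F_0\to K$ with $\iota_j(x_i)=x_{ij}$.

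We now build the torsor. The pair $(a_j,1-a_j)$ lifts to a $U$-torsor over $K(\sqrt{\psi_{(j)}})$. This gives a $(U\wr\Z/2)$-torsor over $K$, with quadratic character $\psi_{(j)}$, for which $\eta_i$ has class $x_{ij}$. For $u\in\Sigma$, the pair $(\iota_j(u),1-\iota_j(u))$ lifts to a $U$-torsor over $K$. Together these form a $D$-torsor with $c_j=\iota_j\circ\lambda$. The four $D$-torsors form a $G_3$-torsor, and since $c_j$ kills $\ker\lambda$, the induced $\Delta$-torsor is $(\psi_1,\psi_2;1,\dots,1)$.

Next consider the $(\Z/2)^2$-torsor $(\psi_1,\psi_2)$, together with $m$ copies of the $A_4$-torsor induced from it. The $m+1$ Brauer classes are equal, so these lift to a $G_2$-torsor. Its induced $\Delta$-torsor is again $(\psi_1,\psi_2;1,\dots,1)$. The two homomorphisms from the absolute Galois group of $K$ to $G_2$ and $G_3$ agree on $\Delta$, so they define a $G_0$-torsor $\xi$. It has $y_j=\set{x_{1j},x_{2j}}$, and hence $I(\xi)$ is non-degenerate.
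\end{proof}

\begin{proof}[Proof of Theorem \ref{G0}(c)]
Let $K$ and $\xi$ be as in Proposition \ref{existence}. Let $\Xi$ be a $G_0$-torsor over an open subscheme of $\P^1_K$ containing $0$ and $\infty$, with fiber $\xi$ at $0$ and fiber $\xi'$ at $\infty$. Apply Lemma \ref{gauss} to the ten classes $\psi_1,\psi_2,c_j(\eta_i)$ of the generic fiber of $\Xi$. Let $I_e$ be the invariant of the generic fiber with respect to the Gauss norm of radius $\rho_e$. Since reduction and specialization are multiplicative,
\[I(\xi)=s_0I_1,\qquad s_\infty I_e=s_0I_{e+1}\ \ (1\leq e<d),\qquad s_\infty I_d=I(\xi').\]
By Proposition \ref{rigidity} and induction on $e$, all of these are equal to $I(\xi)$. So $I(\xi')$ is non-degenerate, and $\xi'$ is not trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be as in Theorem \ref{G0}(b), and let $G:=G_0^N$. Then $BG=(BG_0)^N$ is mixed Tate, and $\set{BG}=\set{BG_0}^N=1$. Let $\xi$ be as in Theorem \ref{G0}(c). The $G$-torsor $(\xi,\dots,\xi)$ does not deform to the trivial torsor, as one sees by projecting to the first factor. By Lemma \ref{deform}, $V/G$ is not retract rational for any faithful representation $V$.
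\end{proof}

\begin{thebibliography}{99}

\bibitem{be}
S. Bloch and H. Esnault.
\newblock The coniveau filtration and non-divisibility for algebraic cycles.
\newblock {\em Math. Ann.}, 304:303--314, 1996.

\bibitem{bogomolov}
F. Bogomolov.
\newblock The Brauer group of quotient spaces of linear representations.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 51:485--516, 1987.

\bibitem{bt}
F. Bogomolov and Yu. Tschinkel.
\newblock Universal spaces for unramified Galois cohomology.
\newblock arXiv:1408.0392, 2014.

\bibitem{conlon}
S. B. Conlon.
\newblock Decompositions induced from the Burnside algebra.
\newblock {\em J. Algebra}, 10:102--122, 1968.

\bibitem{cr}
C. W. Curtis and I. Reiner.
\newblock {\em Methods of representation theory, Vol. II}.
\newblock Wiley, 1987.

\bibitem{ekedahl-inv}
T. Ekedahl.
\newblock A geometric invariant of a finite group.
\newblock arXiv:0903.3148, 2009.

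\bibitem{ekedahl-stacks}
T. Ekedahl.
\newblock The Grothendieck group of algebraic stacks.
\newblock arXiv:0903.3143, 2009.

\bibitem{florence}
M. Florence.
\newblock Z\'ero-cycles de degr\'e un sur les espaces homog\`enes.
\newblock {\em Int. Math. Res. Not.}, 2004(54):2897--2914.

\bibitem{gs}
P. Gille and T. Szamuely.
\newblock {\em Central simple algebras and Galois cohomology}.
\newblock Cambridge University Press, 2006.

\bibitem{gluck}
D. Gluck.
\newblock Idempotent formula for the Burnside algebra with applications to the $p$-subgroup simplicial complex.
\newblock {\em Illinois J. Math.}, 25:63--67, 1981.

\bibitem{glx}
T. Gong, J. Liang and S. Xu.
\newblock Retract rational complex varieties that are not stably rational.
\newblock arXiv:2612.20331, 2026.

\bibitem{jacobinski}
H. Jacobinski.
\newblock Genera and decompositions of lattices over orders.
\newblock {\em Acta Math.}, 121:1--29, 1968.

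\bibitem{kollar}
J. Koll\'ar.
\newblock Nonrational hypersurfaces.
\newblock {\em J. Amer. Math. Soc.}, 8:241--249, 1995.

\bibitem{martino}
I. Martino.
\newblock The Ekedahl invariants for finite groups.
\newblock {\em J. Pure Appl. Algebra}, 220:1294--1309, 2016.

\bibitem{milnor}
J. Milnor.
\newblock Algebraic $K$-theory and quadratic forms.
\newblock {\em Invent. Math.}, 9:318--344, 1970.

\bibitem{padurariu}
T. P\u{a}durariu.
\newblock Groups of order $p^3$ are mixed Tate.
\newblock {\em Rend. Sem. Mat. Univ. Padova}, 152:59--81, 2024. arXiv:1503.04235.

\bibitem{peyre}
E. Peyre.
\newblock Unramified cohomology of degree $3$ and Noether's problem.
\newblock {\em Invent. Math.}, 171:191--225, 2008.

\bibitem{saltman}
D. J. Saltman.
\newblock Noether's problem over an algebraically closed field.
\newblock {\em Invent. Math.}, 77:71--84, 1984.

\bibitem{scavia-nr}
F. Scavia.
\newblock Motivic classes of classifying stacks of finite groups and unramified cohomology.
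\newblock arXiv:2003.06995, 2020.

\bibitem{scavia-mt}
F. Scavia.
\newblock On the mixed Tate property and the motivic class of the classifying stack of a finite group.
\newblock arXiv:2003.10683, 2020.

\bibitem{scavia-group}
F. Scavia.
\newblock On the motivic class of an algebraic group.
\newblock {\em Algebra Number Theory}, 14(4), 2020.

\bibitem{stablyA1}
{\em Stably $\A^1$-connected varieties that are not $\A^1$-connected}.
\newblock Preprint, arXiv:2612.25123, 2026.

\bibitem{topaz}
A. Topaz.
\newblock Commuting-liftable subgroups of Galois groups II.
\newblock arXiv:1208.0583, 2012.

\bibitem{totaro-hyp}
B. Totaro.
\newblock Hypersurfaces that are not stably rational.
\newblock {\em J. Amer. Math. Soc.}, 29:883--891, 2016.

\bibitem{totaro}
B. Totaro.
\newblock The motive of a classifying space.
\newblock {\em Geom. Topol.}, 20(4):2079--2133, 2016.

\bibitem{ware}
R. Ware.
\newblock Valuation rings and rigid elements in fields.
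\newblock {\em Canad. J. Math.}, 33:1338--1355, 1981.

\end{thebibliography}
\end{document}
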